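\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{url}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\DeclarePairedDelimiter\parenv{\lparen}{\rparen}
\DeclarePairedDelimiter\set{\{}{\}}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eqdef}{\triangleq}
\newcommand{\T}{\mathsf{T}}

\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rowsp}{rowsp}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\begin{frontmatter}
\title{Explicit Generalized Covering Codes Near the Ball-Covering Bound}
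\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $t$-th generalized covering radius of a linear code is the number of parity-check columns needed to span any $t$ syndromes. If this radius is $R$ and the redundancy is $r$, the ball-covering bound forces the length to exceed $Rq^{\sigma}/\mathrm{e}$, where $\sigma=t(r-R)/R$. Over small fields, when $t$ and $\sigma$ both grow, codes coming within a polynomial in $\sigma$ of this bound were known only through probabilistic arguments.

In this paper we construct such codes explicitly. For every finite field, every order $t$, and every multiple $R$ of $t$, we obtain length $(\sigma+2)^{O(1)}Rq^{\ceil{\sigma}}$, with an efficient covering algorithm. The case $R=t$ gives strong $s$-blocking sets of size $(2s)^{O(1)}kq^s$ in $\PG(k-1,q)$ for every $q$. The main step is a lossless rank extractor of polynomial size over every finite field, built as a selection network that acts on subspaces. It also gives explicit $(N,s)$-universal sets of size $2^s s^{O(1)}\log N$, improving the 1995 bound $2^s s^{O(\log s)}\log N$ of Naor, Schulman, and Srinivasan.
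\end{abstract}

\end{frontmatter}

\section{Introduction}

Throughout, $q$ is a prime power and $\F_q$ is the field with $q$ elements. The row space of a matrix $A$ is written $\rowsp(A)$, and $\wt(A)$ counts the non-zero columns of $A$. An $[n,n-r]_q$ code $\cC$ is a subspace of $\F_q^n$ of codimension $r$, and $r$ is its redundancy. It is the kernel of a parity-check matrix $H\in\F_q^{r\times n}$ of rank $r$, and the vectors of $\F_q^r$ are called syndromes.

Let $\cC^t$ be the set of $t\times n$ matrices whose rows all lie in $\cC$. The $t$-th generalized covering radius of $\cC$, introduced in~\cite{EliFirSch21a}, is
\[
R_t(\cC) \eqdef \max_{V\in\F_q^{t\times n}} \min_{C\in\cC^t} \wt(V-C).
\]
Equivalently, $R_t(\cC)$ is the least $R$ such that any $t$ syndromes lie in the span of some $R$ columns of $H$. Thus $R_1(\cC)$ is the usual covering radius, and $t\leq R_t(\cC)\leq r$ whenever $t\leq r$. The motivation in~\cite{EliFirSch21a} comes from databases. If $r$ items are stored as the $n$ linear combinations given by the columns of $H$, then any batch of $t$ linear queries can be answered by reading $R_t(\cC)$ stored symbols.

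Lower bounds on $R_t(\cC)$ have recently received much attention. It was conjectured in~\cite{EliFirSch21a} that $R_t(\cC)$ is at least the generalized packing radius of order $t$, a quantity defined from the generalized Hamming weights of~\cite{Wei91}. Yu and Schwartz~\cite{YuSch26} proved this for $t=2$, for rates up to $3/5$, and for long codes of rate bounded away from $1$. Further cases appear in~\cite{EssZab26}, and a computer-assisted proof of the whole conjecture in~\cite{AlfMarNerTro26b}. A main tool in~\cite{YuSch26,AlfMarNerTro26b} is the ball-covering bound of~\cite{EliFirSch21a}. For $R_t(\cC)\leq R\leq r$ it gives
\[
q^{tr}\leq \sum_{i=0}^{R}\binom{n}{i}(q^t-1)^i\leq \binom{n}{R}q^{tR},
\]
and therefore (see also~\cite{AlfMarNerTro26a})
\begin{equation}
\label{eq:ball}
n>\frac{R}{\mathrm{e}}\,q^{\sigma}, \qquad \text{where } \sigma\eqdef\frac{t(r-R)}{R}.
\end{equation}

The opposite problem is to construct codes that approach this bound. For a fixed order and a radius proportional to the length, the ball-covering bound gives the optimal asymptotic rate~\cite{LiShaWei26}. We are interested in explicit codes, with the order allowed to grow. The basic case is the smallest radius, $R=t$, because direct sums then give all the multiples of $t$. Put $s=r-t$. As shown in~\cite{AlfMarNerTro26a}, $R_t(\cC)=t$ exactly when the columns of $H$ form a \emph{strong $s$-blocking set} in $\PG(r-1,q)$, that is, a set of points meeting every subspace of codimension $s$ in a spanning set of that subspace.

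For $s\geq 1$, random constructions give strong $s$-blocking sets of size $O(stq^s)$~\cite{BisDhaHaePot24}, which is within a factor $O(s)$ of~\eqref{eq:ball}. Explicit sets of size $O(rq)$ for $s=1$ were found in~\cite{AloBisDasNer24}. For general $s$, Bishnoi and Tomon~\cite{BisTom26} obtained size $2^{O(s^2\log s)}rq^s$ over fields that are large in terms of $s$. The closest work to ours is that of Guo, Raj, Shangguan, and Zhang~\cite{GuoRajShaZha26}. They match the random bound when $q$ is not a prime and exceeds a polynomial in $s$, and give weaker bounds for the other fields. As far as we know, for $\F_2$, or for any other fixed field, every earlier explicit construction loses a factor that is superpolynomial in $s$.

The same loss occurs in an older problem. An \emph{$(N,s)$-universal set} is a subset of $\F_2^N$ whose projection on any $s$ coordinates is all of $\F_2^s$. For $2\leq s\leq N/2$, the smallest size is between $\Omega(2^s\log N)$ and $O(s2^s\log N)$~\cite{KleSpe73}. The best explicit bound we are aware of is $2^s s^{O(\log s)}\log N$, due to Naor, Schulman, and Srinivasan~\cite{NaoSchSri95}.

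Our contributions are the following. For every $q$, every $t$, and every multiple $R\leq r$ of $t$, we construct a code of redundancy $r$ with $R_t(\cC)\leq R$ and
\[
n\leq(\sigma+2)^{O(1)}\,R\,q^{\ceil{\sigma}},
\]
where the exponent is an absolute constant. By~\eqref{eq:ball}, the length is optimal up to a factor polylogarithmic in $n/R$, and a further factor of at most $q$ when $\sigma$ is not an integer. In particular, we obtain explicit strong $s$-blocking sets of size $(2s)^{O(1)}rq^s$ over every finite field. We also obtain explicit $(N,s)$-universal sets of size $(2s)^{O(1)}2^s\log N$. All three results follow from one theorem: over every finite field there is an explicit family of $(2d)^{O(1)}k$ linear maps $\F_q^k\to\F_q^d$ such that each $d$-dimensional subspace is mapped bijectively by one of them. Such families are called lossless rank extractors, and have been known over large fields since~\cite{GabRaz08} (see also~\cite{ForGur15}). Our constant exponent is very large, and we make no attempt to estimate it. For large non-prime fields the bound of~\cite{GuoRajShaZha26} remains better.

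The rest of the paper is arranged as follows. Section~\ref{sec:prelim} fixes notation and quotes two known results. In Section~\ref{sec:approx} we build families of constant size that move most of the rank of a subspace to its first coordinates. In Section~\ref{sec:exact} we assemble them into a network that moves all of it. The rank extractors are derived in Section~\ref{sec:extract}, and the codes in Section~\ref{sec:codes}.

\section{Preliminaries}
\label{sec:prelim}

Vectors are columns, and $S^\perp$ is the orthogonal complement of a subspace $S$ under the standard bilinear form. A \emph{list} may contain repetitions, and $\E$ denotes the average over a list. All constants are independent of $q$ and of the dimensions. Running times count operations in $\F_q$.

For $1\leq d\leq k$, a \emph{$(k,d)$ rank extractor} is a set $\cM\subseteq\F_q^{d\times k}$ such that, for every $d$-dimensional subspace $U\subseteq\F_q^k$, some $M\in\cM$ is injective on $U$.

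Let $U\subseteq\F_q^m$ be a subspace. For $0\leq p\leq m$, let $\rho_U(p)$ be the dimension of the projection of $U$ on the first $p$ coordinates. Both $\rho_U(p)$ and $p-\rho_U(p)$ are non-decreasing in $p$. We think of $U$ as \emph{sorted} if $\rho_U(p)=\min\set{p,\dim U}$ for all $p$. Any subspace can be sorted by a permutation of the coordinates, but our aim is to sort it using far fewer matrices.

For $0\leq p\leq p'\leq m$, the \emph{window} $(p,p']$ consists of the coordinates $p+1,\dots,p'$. The \emph{section} of $U$ in this window is
\[
U[p,p'] \eqdef \set*{(x_{p+1},\dots,x_{p'}) : x\in U,\ x_1=\dots=x_p=0}.
\]
The rank-nullity theorem gives
\begin{equation}
\label{eq:section}
\rho_U(p+y)=\rho_U(p)+\rho_{U[p,p']}(y), \qquad 0\leq y\leq p'-p.
\end{equation}
To \emph{apply} $G\in\GL_{p'-p}(\F_q)$ in the window $(p,p']$ is to multiply the coordinates in the window by $G$, leaving the others fixed. This replaces the section $S=U[p,p']$ by $GS$. It does not change $\rho_U(y)$ for $y\leq p$ or $y\geq p'$, nor the section in any window disjoint from $(p,p']$.

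We rely on two known results. The first is the existence of explicit dimension expanders over all fields. It follows from the monotone expanders of Bourgain and Yehudayoff, by an observation of Dvir and Shpilka.

\begin{lemma}[{\cite{BouYeh13,DviShp11}}]
\label{lem:knownexp}
There are constants $D_0$ and $0<\alpha\leq 1$ with the following property. For every $m$ one can compute, in time polynomial in $m$, matrices $T_1,\dots,T_{D_0}\in\set{0,1}^{m\times m}$ such that, over any field, every subspace $B$ with $\dim B\leq m/2$ satisfies
\[
\dim(T_1B+\dots+T_{D_0}B)\geq(1+\alpha)\dim B.
\]
\end{lemma}

The cited construction applies to all sufficiently large $m$. For the finitely many other values one may use the $m^2$ matrices with a single non-zero entry.

The second result concerns the Garcia--Stichtenoth tower. As usual, $\cL(aP)$ is the space of functions having no pole outside the place $P$, and a pole of order at most $a$ at $P$.

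\begin{lemma}[{\cite{GarSti96,ShuAleKumStiDeo01}}]
\label{lem:knowntower}
For every prime power $Q$ and every $m\geq 1$ there is a function field over $\F_{Q^2}$ of genus $g\leq Q^m$, with $g=0$ for $m=1$, which has a rational place $P_\infty$ and $(Q-1)Q^m$ further rational places. A basis of $\cL(aP_\infty)$ with distinct pole orders, and its values at these further places, can be computed in time polynomial in $a$ and $Q^m$.
\end{lemma}

\section{Approximate Sorting}
\label{sec:approx}

In this section we construct two families of matrices, whose sizes do not depend on the dimension or on the field. The first, in Lemma~\ref{lem:coarse}, sorts any subspace up to an error that is small relative to the ambient dimension. The second, in Lemma~\ref{lem:fine}, applies only to subspaces of small dimension or codimension. Its error, however, is small relative to that dimension or codimension, and the bound holds on average over the family.

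Both are built from maps that halve the ambient dimension. Maps of this form were used by Li and Zhong~\cite{LiZho24}, who showed that one of them increases the relative dimension of a given subspace. We need the gain to hold on average.

\begin{lemma}
\label{lem:halve}
There are constants $D$ and $0<\gamma<1/2$ with the following property. For every even $m$ one can compute in polynomial time a list of $D$ linear maps $\phi:\F_q^m\to\F_q^{m/2}$ such that every subspace $U\subseteq\F_q^m$ of dimension $u$ satisfies
\[
\E_\phi\dim\phi(U)\geq\frac{u}{2}+\gamma\min\set{u,m-u}.
\]
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_\ell$, with $\ell=2D_0$, be the matrices of Lemma~\ref{lem:knownexp} for dimension $m/2$, together with their transposes. For a subspace $B\subseteq\F_q^{m/2}$ write $B^+\eqdef B+\sum_i T_iB$. With $\kappa\eqdef\alpha/(1+\alpha)$, we claim that
\begin{equation}
\label{eq:expand}
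\dim B^+-\dim B\geq\kappa\min\set{\dim B,\ m/2-\dim B}.
\end{equation}
For $\dim B\leq m/4$ this is immediate from Lemma~\ref{lem:knownexp}. Otherwise $\dim(B^+)^\perp<m/4$. Every $T_i^\T$ maps $(B^+)^\perp$ into $B^\perp$, so $\dim B^\perp\geq(1+\alpha)\dim(B^+)^\perp$, and~\eqref{eq:expand} follows again.

Write the vectors of $\F_q^m$ as pairs $(x,y)$ of halves, and define
\begin{align*}
\phi_a(x,y)&=x, & \phi_b(x,y)&=y, & \phi_0(x,y)&=x+y, & \phi_i(x,y)&=x+T_iy,
\end{align*}
for $1\leq i\leq\ell$. The list consists of $\phi_a,\phi_b,\phi_0$, followed by the pair $\phi_b,\phi_i$ for each $1\leq i\leq \ell$. Its length is $D=2\ell+3$. Define the excess of a map by $\ex(\phi)\eqdef\dim\phi(U)-u/2$, and let $\Delta$ be the largest excess in the list.

We first show that the sum of the excesses is at least $\Delta$. If $(\phi,\phi')$ is injective on $\F_q^m$, then $\ex(\phi)+\ex(\phi')\geq 0$. This applies to any two of $\phi_a,\phi_b,\phi_0$, and to each pair $\phi_b,\phi_i$. In particular, $\Delta\geq 0$. Put $X\eqdef\ex(\phi_a)+\ex(\phi_b)+\ex(\phi_0)$. Then $X$ is at least each of its three terms, and
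\[
X+\ex(\phi_b)=\parenv[\big]{\ex(\phi_a)+\ex(\phi_b)}+\parenv[\big]{\ex(\phi_b)+\ex(\phi_0)}\geq 0.
\]
The sum over the list is at least $X$. For each $1\leq i\leq \ell$ it is also at least $X+\ex(\phi_b)+\ex(\phi_i)\geq\ex(\phi_i)$. Hence it is at least $\Delta$.

It remains to bound $\Delta$ from below. Let
\[
A\eqdef\set{x:(x,0)\in U},\qquad B\eqdef\set{y:(0,y)\in U}.
\]
Then $\dim A=u-\dim\phi_b(U)\geq u/2-\Delta$, and likewise $\dim B\geq u/2-\Delta$. Since $B\subseteq\phi_b(U)$, we also have $\dim B\leq u/2+\Delta$. The spaces $A+B\subseteq\phi_0(U)$ and $A+T_iB\subseteq\phi_i(U)$ have dimension at most $u/2+\Delta$. Thus each $T_iB$ has dimension at most $2\Delta$ modulo $A$, and
\[
\dim B^+\leq\dim(A+B)+2\ell\Delta\leq \frac{u}{2}+(2\ell+1)\Delta.
\]
Together with~\eqref{eq:expand}, this gives
\[
(2\ell+2)\Delta\geq\dim B^+-\dim B\geq\kappa\parenv*{\frac{\min\set{u,m-u}}{2}-\Delta}.
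\]
Therefore $\Delta\geq\kappa\min\set{u,m-u}/(4\ell+6)$, and we may take $\gamma=\kappa/(2D^2)$.
\end{proof}

By an \emph{$h$-fold halving map} we mean a composition $\F_q^m\to\F_q^{m/2^h}$ of $h$ maps, taken from the lists of Lemma~\ref{lem:halve} for the dimensions $m,m/2,\dots,m/2^{h-1}$. There are $D^h$ of these. The next two proofs apply such maps repeatedly, each time to the part of the subspace that has not yet been captured. This is the repeated extraction of Wigderson and Zuckerman~\cite{WigZuc99}.

\begin{lemma}
\label{lem:coarse}
For every $0<\eta\leq 1$ there is a constant $D_1$ with the following property. For every power of two $m$, one can compute in polynomial time at most $D_1$ matrices in $\GL_m(\F_q)$ such that, for every subspace $S\subseteq\F_q^m$, one of them, say $G$, satisfies
\[
\rho_{GS}(p)\geq\min\set{p,\dim S}-\eta m\qquad\text{for all } 0\leq p\leq m.
\]
\end{lemma}

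\begin{proof}
Set $\delta=\eta/2$ and $h=\ceil{1/(2\gamma\delta)}$. If $m<2^h$ we take all the permutation matrices. Assume from now on that $m\geq 2^h$, and put $m'=m/2^h$.

Call the ratio between the dimension of a subspace and the ambient dimension its density. By Lemma~\ref{lem:halve}, a subspace of density $x$ has an image of density at least $x+2\gamma\min\set{x,1-x}$ under one of the maps in the list. So the density can be kept from decreasing, and can be raised by $2\gamma\delta$ as long as it lies in $[\delta,1-\delta]$. Consequently, every subspace of $\F_q^m$ of dimension at least $\delta m$ has an image of dimension at least $(1-\delta)m'$ under some $h$-fold halving map.

For every sequence $\psi_1,\dots,\psi_L$ of $h$-fold halving maps with $0\leq L\leq 2^{h+1}$, form one invertible matrix $G$ whose first rows are a basis for the sum of the row spaces of the $\psi_l$. The number of these matrices is bounded in terms of $\eta$.

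Given $S$, let $S_0=S$. As long as $\dim S_{l-1}\geq\delta m$, choose $\psi_l$ with $\dim\psi_l(S_{l-1})\geq(1-\delta)m'$, and set $S_l=S_{l-1}\cap\ker\psi_l$. Suppose this stops after $L$ steps. Then
\[
(1-\delta)Lm'\leq\dim S-\dim S_L\leq m,
\]
so $Lm'\leq 2m$ and $L\leq 2^{h+1}$. Let $G$ be the matrix formed from this sequence, and let $p_0\leq Lm'$ be the dimension of the sum of the row spaces. We have $\rho_{GS}(p_0)=\dim S-\dim S_L$, whence
\[
p_0-\rho_{GS}(p_0)\leq\delta Lm'\leq\eta m
\qquad\text{and}\qquad
\dim S-\rho_{GS}(p_0)<\delta m.
\]
By monotonicity, the first inequality proves the claim for $p\leq p_0$, and the second proves it for $p\geq p_0$.
\end{proof}

\begin{lemma}
\label{lem:fine}
For every $\epsilon>0$ there are constants $D_2$ and $0<\beta\leq 1$ with the following property. For every power of two $m$, one can compute in polynomial time two lists of exactly $D_2$ matrices in $\GL_{3m}(\F_q)$ such that, for every subspace $S\subseteq\F_q^{3m}$:
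\begin{enumerate}
\item[(a)] If $\dim S\leq\beta m$, then over the first list,
\[ \E_G\bigl[\dim S-\rho_{GS}(m)\bigr]\leq\epsilon\dim S.\]
\item[(b)] If $\dim S^\perp\leq\beta m$, then over the second list,
\[ \E_G\bigl[2m-\rho_{GS}(2m)\bigr]\leq\epsilon\dim S^\perp.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $h\geq 2$ with $\exp(-(1+2\gamma)^h/4)\leq\epsilon$. Put $L=2^{h-2}$, $\beta=1/L$, and $D_2=D^{hL}$. If $m<L$, the hypotheses force $S=0$ in (a) and $S^\perp=0$ in (b), and copies of the identity suffice. So let $m\geq L$.

Embed $\F_q^{3m}$ in $\F_q^{4m}$, and let $\psi:\F_q^{4m}\to\F_q^{\beta m}$ be a uniformly random $h$-fold halving map. Each of its $h$ factors acts on a space of dimension at least $2\beta m$. Hence, for any subspace $S'$ of dimension at most $\beta m$, applying Lemma~\ref{lem:halve} $h$ times gives
\[
\E_\psi\dim\psi(S')\geq\parenv*{\tfrac12+\gamma}^h\dim S'.
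\]
Take independent copies $\psi_1,\dots,\psi_L$, and let $S_0=S$ and $S_l=S_{l-1}\cap\ker\psi_l$. As $\psi_l$ is independent of $S_{l-1}$, under the hypothesis of (a) we obtain
\[
\E\dim S_L\leq\parenv*{1-\parenv*{\tfrac12+\gamma}^h}^L\dim S\leq\epsilon\dim S.
\]
The restrictions of $\psi_1,\dots,\psi_L$ to $\F_q^{3m}$ have $m$ rows in total. For each of the $D_2$ sequences, choose an invertible $G$ such that the span of its first $m$ rows contains all these rows. Then $\dim S-\rho_{GS}(m)\leq\dim S_L$, which proves (a).

For (b), let $J$ be the permutation matrix that reverses the coordinates, and replace each $G$ in the first list by $\tilde G=J(G^{-1})^\T$. Then $(\tilde GS)^\perp=JGS^\perp$. The quantity $2m-\rho_{\tilde GS}(2m)$ is the dimension of the space of vectors in $(\tilde GS)^\perp$ that vanish on the last $m$ coordinates. It therefore equals $\dim S^\perp-\rho_{GS^\perp}(m)$, and (b) follows from (a) applied to $S^\perp$.
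\end{proof}

\section{Exact Sorting}
\label{sec:exact}

We now remove the error completely, with only polynomially many matrices. The direct approach would be to halve the error $\log K$ times, where $2K$ is the ambient dimension. But the smaller the error, the more candidates are needed to locate it, and this leads to $K^{O(\log K)}$ matrices.

We instead follow the design of the Ajtai--Koml\'os--Szemer\'edi sorting network~\cite{AjtKomSze83} and of Pippenger's selection networks~\cite{Pip91}. A central window shrinks by half at each stage, and the errors left outside it are carried back inward, at all scales at once. The role of the misplaced elements is played by deficiencies in the function $\rho_U$. Since Lemma~\ref{lem:fine} holds on average, all the scales can share a single index into its lists. Each stage then involves only a constant number of choices.

\begin{theorem}
\label{th:sort}
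There is a constant $c_0$ with the following property. For every $q$ and every power of two $K\geq 2$, one can compute in time polynomial in $K$ at most $K^{c_0}$ matrices in $\GL_{2K}(\F_q)$ such that, for every $K$-dimensional subspace $U\subseteq\F_q^{2K}$, one of them, say $G$, satisfies $\rho_{GU}(K)=K$.
\end{theorem}

\begin{proof}
Let $D_2$ and $\beta$ be given by Lemma~\ref{lem:fine} with $\epsilon=1/256$. Put $\theta=\beta/8\leq 1/8$, and let $D_1$ be given by Lemma~\ref{lem:coarse} with $\eta=\theta/4$. Write $K=2^N$, and $w_j\eqdef K/2^j$ for $0\leq j\leq N$.

\textbf{The construction.} For $1\leq j\leq N-1$, the left and right windows of level $j$ are
\[
(K-w_{j-1},\,K-w_{j+1}] \qquad\text{and}\qquad (K+w_{j+1},\,K+w_{j-1}].
\]
Both have length $3w_{j+1}$, and the windows whose levels have a given parity are pairwise disjoint. There are stages $i=0,1,\dots,N-2$, and stage $i$ consists of four steps.
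\begin{itemize}
\item
In the \emph{central step}, we apply one of the matrices of Lemma~\ref{lem:coarse} in the window $(K-w_i,K+w_i]$.
\item
We then perform three \emph{sweeps}, which are odd, even, and odd, in that order. In a sweep we choose one index $1\leq\omega\leq D_2$. For every level $1\leq j\leq i+1$ of the given parity, we take the lists of Lemma~\ref{lem:fine} for $m=w_{j+1}$. We apply the $\omega$-th matrix of the first list in the right window of level $j$, and the $\omega$-th matrix of the second list in the left window.
\end{itemize}
After the last stage we permute the four coordinates of the window $(K-2,K+2]$. Our family consists of the products obtained from all possible choices. It has at most $24(D_1D_2^3)^{N-1}\leq K^{c_0}$ members, for a suitable constant $c_0$, and can be computed in polynomial time.

\textbf{The invariant.} Fix $U$. We show how to make the choices, writing $\rho$ for the function $\rho_{U'}$ of the current image $U'$ of $U$. Define
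\begin{align*}
a_j&\eqdef K-w_j-\rho(K-w_j), &
b_j&\eqdef K-\rho(K+w_j), &
z_j&\eqdef a_j+b_j.
\end{align*}
These are non-negative integers, non-decreasing in $j$, and $z_0=0$. We prove by induction on $0\leq i\leq N-1$ that, after stages $0,\dots,i-1$, we can have
\begin{equation}
\label{eq:inv}
\Phi_i\eqdef\sum_{j=1}^{i}16^{\,i-j}z_j\leq\theta w_i.
\end{equation}
For $i=0$ the sum is empty. Assume~\eqref{eq:inv} for some $i\leq N-2$, and set $Z\eqdef\theta w_i$. In particular, $z_i\leq Z$.

\textbf{The central step.} By~\eqref{eq:section}, the section $S$ in the window $(K-w_i,K+w_i]$ has dimension $u=w_i+a_i-b_i$. Apply the matrix $G$ that Lemma~\ref{lem:coarse} provides for $S$. Its error term is $2\eta w_i=Z/2$. The values $a_j,b_j$ with $j\leq i$ do not change.

Let $j\in\set{i+1,i+2}$. Since $z_i\leq w_i/4\leq w_j$, we have $w_i-w_j\leq u\leq w_i+w_j$. Thus, by~\eqref{eq:section}, after the step
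\begin{align*}
\rho(K-w_j)&\geq(K-w_i-a_i)+(w_i-w_j)-Z/2,\\
\rho(K+w_j)&\geq(K-w_i-a_i)+u-Z/2.
\end{align*}
These say that $a_j\leq a_i+Z/2$ and $b_j\leq b_i+Z/2$. Hence,
\begin{equation}
\label{eq:central}
z_{i+1}\leq z_{i+2}\leq 2Z=\beta w_{i+2}.
\end{equation}

\textbf{A sweep.} A sweep changes $a_j$ and $b_j$ only for the levels $j$ that it treats. In particular, $z_{i+2}$ stays fixed during all three sweeps. By monotonicity and~\eqref{eq:central}, at the start of each sweep
\begin{equation}
\label{eq:sparse}
z_{j+1}\leq z_{i+2}\leq\beta w_{j+1}\qquad\text{for all } 1\leq j\leq i+1.
\end{equation}
Let $j$ be a treated level, put $m=w_{j+1}$, and mark the values after the sweep with a prime. We use~\eqref{eq:section} in both windows of level $j$.

In the right window, the section $S$ has dimension $b_{j+1}-b_{j-1}$, and $K+w_j$ is the $m$-th coordinate. If $G$ is applied there, then
\[
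b'_j=b_{j-1}+\parenv[\big]{\dim S-\rho_{GS}(m)}.
\]
In the left window, the section $S$ has codimension $a_{j+1}-a_{j-1}$, and $K-w_j$ is the $2m$-th coordinate. If $G$ is applied there, then
\[
a'_j=a_{j-1}+\parenv[\big]{2m-\rho_{GS}(2m)}.
\]
By~\eqref{eq:sparse}, Lemma~\ref{lem:fine} applies to both sections. Averaging over $\omega$, we get
\begin{equation}
\label{eq:level}
\E_\omega z'_j\leq z_{j-1}+\frac{z_{j+1}}{256}.
\end{equation}

Split $\Phi_{i+1}=\Sigma_{\mathrm{odd}}+\Sigma_{\mathrm{even}}$ according to the parity of $j$. Let $\Sigma$ be the part that the sweep treats, and $\bar\Sigma$ the other part, which does not change. Multiply~\eqref{eq:level} by $16^{\,i+1-j}$ and sum over the treated levels. Each term of $\bar\Sigma$ arises at most twice, each time with the factor $1/16$. The only other terms that may arise are a multiple of $z_0=0$, and $z_{i+2}/256$. So some choice of $\omega$ gives
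\begin{equation}
\label{eq:sweep}
\Sigma'\leq\frac{\bar\Sigma}{8}+\frac{Z}{128}.
\end{equation}

\textbf{Completing the induction.} After the central step,
\[
\Phi_{i+1}=16\Phi_i+z_{i+1}\leq 18Z.
\]
By~\eqref{eq:sweep}, the three sweeps can be chosen so that, successively,
\[
\Sigma_{\mathrm{odd}}\leq 3Z,\qquad
\Sigma_{\mathrm{even}}\leq\frac{2Z}{5},\qquad
\Sigma_{\mathrm{odd}}\leq\frac{Z}{10}.
\]
At the end of the stage we therefore have $\Phi_{i+1}\leq Z/2=\theta w_{i+1}$, which is~\eqref{eq:inv} for $i+1$.

Finally, $w_{N-1}=2$, so~\eqref{eq:inv} gives $z_{N-1}\leq 2\theta<1$, and $z_{N-1}=0$. Thus $\rho(K-2)=K-2$, and the section in $(K-2,K+2]$ has dimension $2$. A permutation of these four coordinates sorts the section, after which $\rho(K)=K$.
\end{proof}

\section{Rank Extractors}
\label{sec:extract}

Two steps lead from Theorem~\ref{th:sort} to the rank extractors that we need. Lemma~\ref{lem:pad} removes the restriction that the subspace has half the ambient dimension. Lemma~\ref{lem:reduce} then makes the dependence on the ambient dimension linear. We combine them in Theorem~\ref{th:extractor}.

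\begin{lemma}
\label{lem:pad}
For all $q$ and $1\leq d\leq k$, a $(k,d)$ rank extractor of size at most $(2k)^{c_0}$ can be computed in time polynomial in $k$.
\end{lemma}

\begin{proof}
Let $K\geq 2$ be a power of two with $k\leq K\leq 2k$. Split the coordinates as
\[
\F_q^{2K}=\F_q^k\oplus W\oplus W',\qquad \dim W=K-d.
\]
For each matrix of Theorem~\ref{th:sort}, let $\pi:\F_q^{2K}\to\F_q^K$ be given by its first $K$ rows. Discard $\pi$ if it is not injective on $W$. Otherwise choose a surjection $\tau:\F_q^K\to\F_q^d$ with kernel $\pi(W)$, and include the restriction of $\tau\pi$ to $\F_q^k$ in the extractor.

If $U\subseteq\F_q^k$ has dimension $d$, then $U\oplus W$ has dimension $K$, so some $\pi$ is injective on it. This $\pi$ is not discarded, and $\tau\pi$ is injective on $U$.
\end{proof}

The next lemma is the function-field version of the construction in~\cite{GabRaz08}, an approach due to~\cite{GuoRajShaZha26}. We include a proof in the form that we need.

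\begin{lemma}
\label{lem:reduce}
For all $q$ and $1\leq d\leq k$ there is an integer $k_0$ with $d\leq k_0\leq 6d^2$ for which the following holds. In time polynomial in $k$ and $q$, one can compute at most $6d^4k$ linear maps $\F_q^k\to\F_q^{k_0}$ such that, for every $d$-dimensional subspace $U\subseteq\F_q^k$, one of them is injective on $U$.
\end{lemma}

\begin{proof}
Let $Q=q^\ell$ be the least power of $q$ with $Q\geq 4d^2$, so that $\ell\leq 3d$. Let $m\geq 1$ be minimal with $Q^{m+1}\geq 4d^2k$, and take the function field of Lemma~\ref{lem:knowntower}. Its genus satisfies $g\leq 4d^2k$, because either $m=1$ or $Q^m<4d^2k$. Moreover,
\[
d^2(k+g)\leq\frac{Q^{m+1}}{4}+\frac{Q^{m+1}}{4}<(Q-1)Q^m.
\]
We may thus select $d^2(k+g)+1\leq 6d^4k$ rational places other than $P_\infty$.

By the Riemann--Roch theorem there are $f_1,\dots,f_k\in\cL((k+g)P_\infty)$ with pole orders $\nu_1<\dots<\nu_k$. Let $\Gamma$ be the $d\times k$ matrix whose $(i,j)$ entry is the $i$-th power of $f_j$. Let $Y\in\F_q^{k\times d}$ have a basis of $U$ as its columns. The Cauchy--Binet formula gives
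\begin{equation}
\label{eq:binet}
\det(\Gamma Y)=\sum_{I}\det(\Gamma_I)\det(Y_I),
\end{equation}
where $I=\set{j_1<\dots<j_d}$ selects columns of $\Gamma$ and rows of $Y$.

By the strict rearrangement inequality, $\det(\Gamma_I)$ has pole order exactly $\sum_i i\nu_{j_i}$. Choose independent rows of $Y$ greedily, from the last row to the first. This yields a set $I^*=\set{j^*_1<\dots<j^*_d}$ such that $j_i\leq j^*_i$ for all $i$, whenever $\det(Y_I)\neq 0$. The term of $I^*$ in~\eqref{eq:binet} therefore has a strictly larger pole order than every other non-zero term. Hence $\det(\Gamma Y)$ is a non-zero element of $\cL(d^2(k+g)P_\infty)$, and it cannot vanish at all the selected places.

At a place $P$ where it does not vanish, $\Gamma(P):\F_q^k\to\F_{Q^2}^d$ is injective on $U$. Identifying $\F_{Q^2}^d$ with $\F_q^{k_0}$, where $k_0=2\ell d$, completes the proof.
\end{proof}

\begin{theorem}
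\label{th:extractor}
There is a constant $c$ such that, for every prime power $q$ and all $1\leq d\leq k$, a $(k,d)$ rank extractor over $\F_q$ of size at most $(2d)^ck$ can be computed in time polynomial in $k$ and $q$.
\end{theorem}

\begin{proof}
Compose each map of Lemma~\ref{lem:reduce} with each member of the $(k_0,d)$ rank extractor of Lemma~\ref{lem:pad}. The result is a $(k,d)$ rank extractor, and its size is at most
\[
6d^4k\,(12d^2)^{c_0}\leq(2d)^{4c_0+4}k. \qedhere
\]
\end{proof}

\section{Covering Codes}
\label{sec:codes}

We can now construct the codes. Their parity-check columns are the points of a small number of subspaces, namely, the row spaces of a rank extractor. This way of obtaining strong blocking sets is known~\cite{FanSzi16,GuoRajShaZha26}, and rests on the following lemma.

\begin{lemma}
\label{lem:span}
Let $1\leq t\leq r$, and let $\cM$ be an $(r,r-t+1)$ rank extractor. Then every $t$-dimensional subspace $V\subseteq\F_q^r$ satisfies
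\[
V=\sum_{M\in\cM}\parenv[\big]{V\cap\rowsp(M)}.
\]
\end{lemma}

\begin{proof}
Suppose the sum lies in a subspace $V'\subset V$ of dimension $t-1$. Then $(V')^\perp$ has dimension $r-t+1$, so some $M\in\cM$ is injective on it. Taking orthogonal complements, $\rowsp(M)+V'=\F_q^r$. Write any $v\in V\setminus V'$ as $v=x+v'$, with $x\in\rowsp(M)$ and $v'\in V'$. Then $x$ lies in $V\cap\rowsp(M)$ but not in $V'$, a contradiction.
\end{proof}

\begin{theorem}
\label{th:main}
There is a constant $c'$ with the following property. Let $q$ be a prime power, let $1\leq t\leq R\leq r$ with $t$ dividing $R$, and put $\sigma=t(r-R)/R$. Then there is an $[n,n-r]_q$ code $\cC$ with
\[
R_t(\cC)\leq R \qquad\text{and}\qquad n\leq(\sigma+2)^{c'}R\,q^{\ceil{\sigma}},
\]
whose parity-check matrix can be computed in time polynomial in $n$ and $q$. Given any $t$ syndromes, at most $R$ columns whose span contains them can be found in time polynomial in $r$ and $q$.
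\end{theorem}

\begin{proof}
Assume first that $R=t$, so that $\sigma=s\eqdef r-t$. Let $\cM$ be the $(r,s+1)$ rank extractor of Theorem~\ref{th:extractor}. For every $M\in\cM$, put into $H$ one non-zero vector from each one-dimensional subspace of $\rowsp(M)$. The number of columns is
\begin{equation}
\label{eq:length}
n\leq\abs{\cM}\,\frac{q^{s+1}-1}{q-1}\leq 2(2s+2)^c\,r\,q^s.
\end{equation}
Any $t$ syndromes lie in a $t$-dimensional subspace $V$. By Lemma~\ref{lem:span}, $V$ has a basis made of columns of $H$. Hence $H$ has rank $r$, and its code satisfies $R_t(\cC)=t$. To find the basis, compute a basis of $V\cap\rowsp(M)$ for each $M\in\cM$, select $t$ independent vectors among those obtained, and rescale them.

In general, write $r$ as a sum of $R/t$ integers $r_l$ that differ by at most $1$. Their average is $t+\sigma$, so $0\leq r_l-t\leq\ceil{\sigma}$. Let $H$ be block diagonal, with its $l$-th block the matrix just constructed for redundancy $r_l$. The projections of $t$ syndromes on a block lie in the span of $t$ columns of that block. The syndromes thus lie in the span of $R$ columns of $H$, which are found block by block. Summing~\eqref{eq:length} over the blocks, and using $r=R(1+\sigma/t)$, we obtain
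\[
n\leq 2(2\ceil{\sigma}+2)^c\,r\,q^{\ceil{\sigma}}\leq(\sigma+2)^{2c+2}R\,q^{\ceil{\sigma}}. \qedhere
\]
\end{proof}

For a radius that is not a multiple of $t$, the theorem may be applied to the largest multiple of $t$ below it. We do not claim that the resulting length is close to~\eqref{eq:ball}.

In geometric terms, the first part of the proof, with $r=k$ and $t=k-s$, reads as follows.

\begin{corollary}
\label{cor:blocking}
For every prime power $q$ and all $1\leq s<k$, a strong $s$-blocking set in $\PG(k-1,q)$ of size at most $2(2s+2)^ckq^s$ can be computed in time polynomial in $k$ and $q^s$.
\end{corollary}

Our last application is to universal sets, which we construct over every finite field.

\begin{corollary}
\label{cor:universal}
For every prime power $q$, every $N\geq 2$, and every $1\leq s\leq N$, one can compute in time polynomial in $N$ and $q^s$ a subset of $\F_q^N$ of size at most
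\[
(2s)^{c+1}\,q^s\,\ceil{\log_qN}
\]
whose projection on any $s$ coordinates is all of $\F_q^s$.
\end{corollary}

\begin{proof}
Let $\ell=\ceil{\log_qN}$, and choose distinct $\xi_1,\dots,\xi_N\in\F_{q^\ell}$. Regard $v_j=(1,\xi_j,\dots,\xi_j^{s-1})$ as a vector of $\F_q^{s\ell}$. Any $s$ of these vectors are linearly independent, by the Vandermonde determinant. Let $\cM$ be the $(s\ell,s)$ rank extractor of Theorem~\ref{th:extractor}, and take the set
\[
\set*{\parenv*{y^\T Mv_1,\dots,y^\T Mv_N} : y\in\F_q^s,\ M\in\cM}.
\]
Its size is at most $q^s(2s)^cs\ell$. Given distinct indices $j_1,\dots,j_s$, some $M\in\cM$ is injective on the span of $v_{j_1},\dots,v_{j_s}$. Then $Mv_{j_1},\dots,Mv_{j_s}$ is a basis of $\F_q^s$, so every pattern appears on these coordinates as $y$ varies.
\end{proof}

\end{document}
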